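\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\ul}{\mathrm{ul}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\allowdisplaybreaks

\begin{document}

\begin{abstract}
For the focusing modified Korteweg-de Vries equation, we prove that a finite or countable family of solitons and breathers, with distinct velocities and finite total mass, is the asymptotic profile of exactly one solution. No sign condition on the velocities and no rate of convergence are assumed. Uniqueness holds in $H^s$ for every $s>-1/2$, and convergence along one sequence of times, in any Sobolev norm, is enough. For finite families, we find the optimal exponential rate and show that the velocities have to be distinct.

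We also prove a soliton-breather resolution for all initial data in $L^2$, with a remainder that tends to zero in the uniformly local $L^2$ norm.
\end{abstract}

\title[Unconditional uniqueness of multi-breathers]{Unconditional uniqueness of multi-breathers and soliton-breather resolution for the modified Korteweg-de Vries equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

\subsection{Setting of the problem}

This paper is about real solutions of the focusing modified Korteweg-de Vries equation
\begin{equation}\label{mKdV}\tag{mKdV}
u_t+(u_{xx}+u^3)_x=0,\qquad (t,x)\in\R^2 .
\end{equation}
Its flow preserves the mass $M[u]:=\frac12\int u^2\,dx$. Harrop-Griffiths, Killip and Vi\c san \cite[Theorem 1.1]{HKV} showed that, for every $s$ above the scaling exponent $-\frac12$, the flow on the Schwartz class extends to a continuous map $\R\times H^s\to H^s$. An \emph{$H^s$ solution} will mean a trajectory of this flow. By classical uniqueness, any solution in $\mathcal C([T,+\infty),H^2)$ is the restriction of such a trajectory.

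The basic localized solutions are the \emph{solitons}
\[
\pm\frac{\sqrt{2c}}{\cosh\big(\sqrt c\,(x-x_0-ct)\big)},\qquad c>0,\ x_0\in\R,
\]
and the \emph{breathers} of Wadati \cite{Wa},
\[
2\sqrt2\,\partial_x\arctan\Big(\frac\beta\alpha\,\frac{\sin(\alpha y_1)}{\cosh(\beta y_2)}\Big),\qquad
\begin{aligned}y_1&=x+(\alpha^2-3\beta^2)t+x_1,\\ y_2&=x+(3\alpha^2-\beta^2)t+x_2,\end{aligned}
\]
where $\alpha,\beta>0$ and $x_1,x_2\in\R$. Their stability is studied in \cite{AM1,AM2,KT2}. We attach to the soliton the eigenvalue $\zeta=\sqrt c$, and to the breather the two eigenvalues $\zeta=\beta\pm i\alpha$. In both cases, the object decays in space at the rate $\re\zeta$ and travels with the velocity
\[
v(\zeta):=(\re\zeta)^2-3(\im\zeta)^2 .
\]
Note that $v(i\xi)=-3\xi^2$ is the group velocity of linear waves of frequency $\xi$.

Martel \cite{Ma} proved that a sum of solitons with distinct velocities is the limit of a unique $H^1$ solution. Semenov \cite{Se} considered a finite sum $P$ of solitons and breathers with distinct velocities. He constructed a smooth solution $p$, the \emph{multi-breather}, such that $p(t)-P(t)\to0$ exponentially in every $H^s$ as $t\to+\infty$. He proved that $p$ is the only solution with $\|u(t)-P(t)\|_{H^2}\to0$ if all the velocities are positive. For general velocities, he obtained uniqueness among the solutions that converge like $t^{-N}$ with $N$ large, following C\^ote and Friederich \cite{CF}. Later, C\^ote and Semenov \cite{CS} allowed one nonpositive velocity with no assumption on the rate. To our knowledge, this is the best result stated so far. The restriction comes from the monotonicity formulas, which require cut-offs moving to the right, whereas a breather of negative velocity travels among the linear waves.

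The converse question is the \emph{soliton-breather resolution}: does every solution split into such objects and radiation? Chen and Liu \cite{CL} proved this, with precise asymptotics for the radiation, for generic data in weighted Sobolev spaces. Without weights, there may be infinitely many eigenvalues as well as singular spectrum, and we know of no corresponding result for \eqref{mKdV}. For the Benjamin-Ono equation, the behaviour of $L^2$ solutions in windows moving at constant speed was recently found by Badreddine, Killip and Vi\c san \cite{BKV}, and solutions with infinitely many solitons were studied by Gassot and G\'erard \cite{GG}. Both works use an explicit formula for that equation. Infinite families of solitons also appear in \cite{GKZ} for KdV and in \cite{LT} for nonlinear Schr\"odinger equations.

\subsection{Main results}

Let $(P_j)_{j\ge1}$ be a finite or countable family of solitons and breathers. We write $v_j$ for the velocity of $P_j$, $\beta_j$ for its decay rate, and $P^N:=\sum_{j\le N}P_j$.

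\begin{thm}\label{thm:main}
Assume that the $v_j$ are pairwise distinct and that $\sum_jM[P_j]<\infty$.
\begin{enumerate}
\item[(i)] There is an $L^2$ solution $p$ of \eqref{mKdV}, of mass $\sum_jM[P_j]$, such that for every $N$
\[
\lim_{t\to+\infty}M[p(t)-P^N(t)]=\sum_{j>N}M[P_j].
\]
\item[(ii)] Let $u$ be an $H^s$ solution with $s>-\frac12$. If, for some $\sigma\in\R$,
\begin{equation}\label{eq:hyp}
\liminf_{N\to\infty}\ \liminf_{t\to+\infty}\|u(t)-P^N(t)\|_{H^\sigma}=0,
\end{equation}
then $u=p$.
\item[(iii)] Let $u$ be an $L^2$ solution. Assume that for each $j$ there is a sequence $t_n\to+\infty$ along which $(u-P_j)(t_n,\cdot+v_jt_n)\rightharpoonup0$ in $L^2$. Then $M[u]\ge\sum_jM[P_j]$, and equality holds only for $u=p$.
\end{enumerate}
\end{thm}

We call $p$ the multi-breather associated to $(P_j)$. For a finite family with sum $P$, condition \eqref{eq:hyp} says that $u-P\to0$ in some Sobolev space along some sequence of times. Thus (ii) removes all the conditions on signs and rates from \cite{Se,CS}. Part (iii), applied to finite subfamilies, shows that an $L^2$ solution cannot contain a family of infinite mass.

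\begin{thm}\label{thm:finite}
Let $P=P_1+\dots+P_J$ with $2\le J<\infty$.
\begin{enumerate}
\item[(i)] Assume that the velocities are distinct, and set
\[
\theta_*:=\min_{i\ne j}\beta_i|v_i-v_j| .
\]
Then $p$ is smooth and, for every $s\in\R$,
\[
0<\limsup_{t\to+\infty}e^{\theta_*t}\|p(t)-P(t)\|_{H^s}<\infty .
\]
\item[(ii)] Assume that two velocities coincide and that $P_i\ne-P_j$ for all $i,j$. Then no $H^s$ solution $u$, $s>-\frac12$, satisfies $\lim_{t\to+\infty}\|u(t)-P(t)\|_{H^\sigma}=0$, whatever $\sigma\in\R$.
\end{enumerate}
\end{thm}

For comparison, the exponent in \cite{Se} is $\frac1{32}\min_j\beta_j\cdot\min_{i\neq j}|v_i-v_j|$.

Our last result needs the spectral data of a real function $u\in L^2$, which are constructed in Section \ref{sec:constr}. The reciprocal of its transmission coefficient is a holomorphic function on $\HH:=\{\re\zeta>0\}$, conserved by the flow, of the form
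\begin{equation}\label{eq:fact}
a(\zeta)=\prod_k b_{\zeta_k}(\zeta)\,\exp\Big(-\int_\R\frac{d\mu(\xi)}{\zeta-i\xi}\Big),\qquad b_\lambda(\zeta):=\frac{\zeta-\lambda}{\zeta+\bar\lambda}.
\end{equation}
Here $\mu$ is a finite positive measure, and
\begin{equation}\label{eq:trace}
M[u]=2\sum_k\re\zeta_k+\mu(\R).
\end{equation}
The zeros $\zeta_k$, repeated according to multiplicity, are the \emph{eigenvalues} of $u$. Each of them has a \emph{norming constant} $\gamma_k\in\C^*$; for a solution, we take it at $t=0$.

\begin{defn}
We say that $u$ is \emph{reflectionless} if $\mu=0$. A \emph{bound state} is a nonzero reflectionless function whose eigenvalues are simple and all have the same velocity $v(\zeta_k)$.
\end{defn}

Solitons and breathers at a fixed time are bound states. The other bound states are explicit nonlinear superpositions of solitons and breathers that travel together (Proposition \ref{prop:refl}). We set $\|f\|_{\ul}:=\sup_y\|f\|_{L^2(y,y+1)}$.

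\begin{thm}\label{thm:res}
Let $u$ be any $L^2$ solution of \eqref{mKdV}.
\begin{enumerate}
\item[(i)] Every sequence $t_n\to+\infty$ has a subsequence with the following property. There are at most countably many bound states $w_j$, and centers $x_n^j$, such that $x^j_n/t_n$ tends to the velocity of $w_j$, $|x_n^j-x_n^{j'}|\to\infty$ for $j\ne j'$, and the remainders $r_n^N:=u(t_n)-\sum_{j\le N}w_j(\cdot-x_n^j)$ satisfy
\[
\lim_{N\to\infty}\limsup_{n\to\infty}\|r^N_n\|_{\ul}=0,\qquad \lim_{N\to\infty}\lim_{n\to\infty}M[r_n^N]=\mu(\R).
\]
An eigenvalue of $u$ of multiplicity $d$ is an eigenvalue of exactly $d$ of the $w_j$, and the $w_j$ have no other eigenvalues.
\item[(ii)] Assume that the eigenvalues are simple, and that $\mu(\{\xi\})=0$ whenever $-3\xi^2$ is the velocity of an eigenvalue. Let $p$ be the reflectionless solution with eigenvalues $\zeta_k$ and norming constants $\gamma_k\delta_k$, where
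\[
\delta_k:=\exp\Big(-\int_\R\frac{\sgn(v(\zeta_k)+3\xi^2)}{\zeta_k-i\xi}\,d\mu(\xi)\Big).
\]
Then $\|u(t)-p(t)\|_{\ul}\to0$ as $t\to+\infty$. If only conjugate eigenvalues share a velocity, $p$ is one of the multi-breathers of Theorem \ref{thm:main}.
\end{enumerate}
If $u(0)\in H^1$, both statements also hold with the $L^\infty$ norm in place of $\|\cdot\|_\ul$.
\end{thm}

\begin{rem}
Part (i) has no hypothesis on the data. The exact trajectories in (ii) are obtained under the two stated assumptions, which we have not removed. We do not describe the radiation beyond its mass and its local decay. Unlike the variational method of \cite{Se,CS}, our proofs depend on the Lax pair.
\end{rem}

\subsection{Outline of the proof}

\subsubsection{Existence and uniqueness}
We work with the matrix $\Theta$ of the two Jost solutions of the Zakharov-Shabat system \cite{ZS}. For every $L^2$ potential, $\Theta$ is bounded and holomorphic on $\HH$, and $\det\Theta=a$. If $a$ is a Blaschke product with simple zeros, then $\Theta$ is determined by its kernels at these zeros, and it is a Blaschke-Potapov product \cite{Po}. This gives a formula for $p$. Conversely, the eigenvalues of a weak limit of translates of $u$ are eigenvalues of $u$. So a solution that contains all the $P_j$ and has no extra mass is reflectionless by \eqref{eq:trace}, and it is given by the same formula.

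The trace formula and the dressing construction of finite reflectionless potentials are classical; see \cite{ZS,FT}, and \cite{KT1} for rough data. Hardy space factorization was used for the discrete analogue of this system in \cite{Ts}. For finite families, the fact that a solution converging to $P$ is reflectionless could also be drawn from the uniform stability theorem of Koch and Tataru \cite{KT2}. They recall, referring to \cite{FT}, the analogous existence and uniqueness statement for finitely many solitons of the cubic Schr\"odinger equation in $L^2$.

\subsubsection{The resolution}
The values of $\Theta$ at two points of space-time are related by an \emph{entire} matrix, unitary on $i\R$. By the maximum principle, the spectral data of a weak limit taken along $x\sim v_*t$ are then carried by the curve $v(\zeta)=v_*$. Two obstructions remain: multiple zeros, and atoms of $\mu$ at the points where this curve meets $i\R$. Atoms do occur, at least for complex potentials \cite{Rogue}. We exclude both from the limit with a Wronskian in $\zeta$, used as in the second main theorem of value distribution theory (compare \cite{ES}). The conclusion that limits are reflectionless is reminiscent of Remling's theorem \cite{Re} on spatial shifts of Jacobi matrices.

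\subsubsection{Organisation of the paper}
Section \ref{sec:constr} sets up the spectral data and proves Theorem \ref{thm:main}(i). Section \ref{sec:rate} proves Theorem \ref{thm:finite}(i). The remaining parts of these two theorems are proved in Section \ref{sec:uniq}, and Theorem \ref{thm:res} in Section \ref{sec:res}. The Appendix contains the explicit computations.

\section{Construction of a multi-breather in $L^2(\R)$}\label{sec:constr}

We write $q:=u/\sqrt2$, so that $\|q\|_{L^2}^2=M[u]$. The Fourier transform is unitary, $(e_1,e_2)$ is the canonical basis of $\C^2$, $\sigma_3:=\diag(1,-1)$, and $\adj$ denotes the adjugate matrix. The limit $\zeta\to+\infty$ is taken along the real axis. For the standard facts on bounded holomorphic functions in a half-plane, we refer to \cite[Chapters 5 and 6]{RR}.

\subsection{Elementary results}

For real $u\in L^2$ and $\zeta\in\HH$, consider the system
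\begin{equation}\label{eq:ZS}
\psi_x=U\psi,\qquad U:=\begin{pmatrix}\zeta/2&q\\-q&-\zeta/2\end{pmatrix}.
\end{equation}

\begin{lem}\label{lem:jost}
The system \eqref{eq:ZS} has unique solutions $e^{\zeta x/2}m^-$ and $e^{-\zeta x/2}m^+$ such that $m^-\to e_1$ as $x\to-\infty$ and $m^+\to e_2$ as $x\to+\infty$. The \emph{Jost matrix} $\Theta(x,\zeta):=(m^-,m^+)$ is holomorphic in $\zeta$, and the following hold.
\begin{enumerate}
\item[(a)] If $e^{\zeta x/2}m$ is a solution and $m$ is bounded near $-\infty$, then $m$ is a multiple of $m^-$.
\item[(b)] $0<|m^-|\le1$, and $|m^-|$ is nonincreasing in $x$.
\item[(c)] $|m_1^-(x)-1|\le\|q\|^2_{L^2(-\infty,x)}/\re\zeta$ and $|m^-_2(x)|\le\|q\|_{L^2}/\sqrt{2\re\zeta}$.
\item[(d)] $a:=\det\Theta$ does not depend on $x$, and $|a|\le1$. Moreover, $\Theta\to\diag(1,a)$ as $x\to-\infty$ and $\Theta\to\diag(a,1)$ as $x\to+\infty$.
\item[(e)] For real $\zeta>0$, $\displaystyle\Big|1-a(\zeta)-\int\frac{\zeta|\hat q(\xi)|^2}{\zeta^2+\xi^2}\,d\xi\Big|\le\frac{M[u]^2}{\zeta^2}$.
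\end{enumerate}
The mirror images of (a), (b), (c) hold for $m^+$.
\end{lem}

\begin{proof}
The equations for $m^-$ are $m_1'=qm_2$ and $m_2'=-\zeta m_2-qm_1$. Let $k(x):=e^{-\zeta x}\mathbf 1_{x>0}$. If $m$ is bounded near $-\infty$, then $m_2=-k*(qm_1)$. Hence $m_2\to0$ at $-\infty$, $qm_2$ is integrable there, and for some constant $A$,
\[
m_1(x)=A-\int_{-\infty}^xq\cdot k*(qm_1).
\]
By Young's inequality, this integral operator has norm at most $\|q\|^2_{L^2(-\infty,x_0)}/\re\zeta$ on $L^\infty(-\infty,x_0)$. For $x_0$ negative enough, the Neumann series gives existence, uniqueness, holomorphy and (a). The identity $(|m|^2)'=-2\re\zeta\,|m_2|^2$ gives (b), and then the integral equations give (c). Changing $x$ into $-x$ and exchanging the components gives the statements on $m^+$.

Since $\tr U=0$, the determinant is constant. The off-diagonal entries of $\Theta$ are convolutions of two $L^2$ functions, so they vanish at $\pm\infty$. This proves (d). Finally, $1-a=\int q\cdot k*(qm_1^-)$. Replacing $m_1^-$ by $1$, with the error given by (c), we get (e) from Plancherel's theorem.
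\end{proof}

If $a(\zeta_k)=0$, the two Jost solutions are proportional. The norming constant $\gamma_k\in\C^*$ is defined by
\[
\ker\Theta(x,\zeta_k)=[\gamma_ke^{\zeta_kx}],\qquad\text{where}\quad [E]:=\C\,(Ee_1+e_2),\quad[\infty]:=\C e_1 .
\]
As $q$ is real, $\Theta(x,\bar\zeta)=\overline{\Theta(x,\zeta)}$. So the set of pairs $(\zeta_k,\gamma_k)$ is invariant under conjugation; we call such data \emph{symmetric}.

Let $\cA$ be the set of holomorphic functions $f$ on $\HH$ with $|f|\le1$ and $f(\zeta)=1+O(1/\zeta)$ as $\zeta\to+\infty$.

\begin{lem}\label{lem:fact}
Every $f\in\cA$ has a unique representation \eqref{eq:fact}, with a finite positive measure $\mu_f$, and $\lim_{\zeta\to+\infty}\zeta(1-f(\zeta))=2\sum_k\re\zeta_k+\mu_f(\R)$. In particular, \eqref{eq:trace} holds with $\mu=\mu_a$, and $\mu$ is even.
\end{lem}

\begin{proof}
By the canonical factorization, there are a unique constant $\rho\ge0$ and a unique positive measure $\mu_f$ such that
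\[
-\log|f(\zeta)|=-\sum_k\log|b_{\zeta_k}(\zeta)|+\int\re\frac1{\zeta-i\xi}\,d\mu_f(\xi)+\rho\re\zeta .
\]
Multiply by $\zeta$ and let $\zeta\to+\infty$. Fatou's lemma shows that $\rho=0$ and that $2\sum_k\re\zeta_k+\mu_f(\R)$ is finite. Since $1-b_\lambda(\zeta)=2\re\lambda/(\zeta+\bar\lambda)$, the right-hand side of \eqref{eq:fact} converges and tends to $1$ at $+\infty$, so it equals $f$. The limit follows by dominated convergence. Lemma \ref{lem:jost}(e) gives $a\in\cA$ and $\zeta(1-a(\zeta))\to M[u]$, and $\mu$ is even because $a(\bar\zeta)=\overline{a(\zeta)}$.
\end{proof}

When several functions are involved, we write $\Theta_w$, $m_w^\pm$, $a_w$, $\mu_w$ for the objects attached to $w$.

\begin{lem}\label{lem:weak}
Let $u_n\rightharpoonup w$ in $L^2$. Along a subsequence, there are $A_-,A_+\in\cA$ such that
\[
\Theta_{u_n}(x,\zeta)\to\Theta_w(x,\zeta)\diag\big(A_-(\zeta),A_+(\zeta)\big)
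\]
locally uniformly on $\R\times\HH$. In particular, $a_{u_n}\to A_-A_+a_w$. If $u_n\to w$ in $L^2$, then $A_\pm=1$. If $a_{u_n}$ does not depend on $n$, then $u_n\to w$ in $L^2_\loc$.
\end{lem}

\begin{proof}
The matrices $\Theta_{u_n}$ are uniformly bounded. They are locally equicontinuous in $x$ by \eqref{eq:ZS}, and in $\zeta$ by Cauchy's estimates. The columns of a limit are bounded solutions of the equations with potential $w$. By Lemma \ref{lem:jost}(a), they are of the form $A_\pm(\zeta)m^\pm_w$, and $A_\pm$ are holomorphic since $m^\pm_w\neq0$. Letting $x\to\pm\infty$ in (b) and (c), we find that $A_\pm\in\cA$, and that $A_\pm=1$ if the convergence is strong.

If $a_{u_n}=a$ for all $n$, then the $u_n$ have a common mass $M$, and (e) gives
\[
\int\frac{\xi^2|\hat q_n(\xi)|^2}{\zeta^2+\xi^2}\,d\xi\le M-\zeta(1-a(\zeta))+\frac{M^2}\zeta .
\]
The right-hand side tends to $0$ as $\zeta\to+\infty$. Hence $(u_n)$ is precompact in $L^2_\loc$.
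\end{proof}

\begin{lem}\label{lem:max}
Let $a=a_u$ with $M[u]\le M$. Let $\Omega\subset\C$ be open and $K\subset\Omega\cap\overline\HH$ be compact. Let $G$ be an entire function with $|G|\le1$ on $i\R$ and $|aG|\le L$ on $\Omega\cap\HH$. Then $|G(\zeta)|\le e^{C\re\zeta}$ on $K$, where $C$ depends only on $\Omega$, $K$, $L$ and $M$.
\end{lem}

\begin{proof}
Let $h:=\log^+|G|$ on $\overline\HH$ and $h:=0$ elsewhere. This function is continuous and subharmonic on $\C$. By \eqref{eq:fact},
\[
\log\frac1{|a(\zeta)|}\le\sum_k\frac{2\re\zeta_k}{|\zeta-\zeta_k|}+\int\frac{d\mu(\xi)}{|\zeta-i\xi|},
\]
and the integral of the right-hand side over a disc of radius $r$ is at most $2\pi rM$. Hence $h\le\log^+L+2M/r$ at the center of any disc of radius $r$ contained in $\Omega$. This proves the claim away from $i\R$. On a small half-disc centered at a point of $K\cap i\R$, the function $h$ is therefore at most a constant times the harmonic measure of the semicircle, which is $O(\re\zeta)$ near the center.
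\end{proof}

\subsection{Evolution of the spectral data}

For a solution $u$, we write $\Theta(t,x,\zeta)$ for the Jost matrix of $u(t)$.

\begin{lem}\label{lem:T}
Let $u$ be an $L^2$ solution, let $t,x,y\in\R$, and set $\phi:=\zeta(x-y)-\zeta^3t$. There is an entire matrix function $T$ of determinant $1$, unitary on $i\R$, such that
\begin{equation}\label{eq:T}
\Theta(t,x,\zeta)\,e^{\phi\sigma_3/2}=T(\zeta)\,\Theta(0,y,\zeta),\qquad\zeta\in\HH .
\end{equation}
Consequently, $a$ is conserved, and the norming constants of $u(t)$ are $\gamma_ke^{-\zeta_k^3t}$.
\end{lem}

\begin{proof}
If $u$ is a Schwartz solution, then $\Psi:=\Theta e^{(\zeta x-\zeta^3t)\sigma_3/2}$ satisfies $\Psi_x=U\Psi$ and $\Psi_t=V\Psi$; see Section \ref{app:lax}. The matrices $U$ and $V$ are polynomial in $\zeta$, traceless, and anti-Hermitian for $\zeta\in i\R$. We take for $T$ the propagator of these equations from $(0,y)$ to $(t,x)$.

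In general, approximate $u(0)$ in $L^2$ by Schwartz functions. The Jost matrices at times $0$ and $t$ converge, by the continuity of the flow and Lemma \ref{lem:weak}. For the approximations, \eqref{eq:T} gives
\[
a_nT_n=\Theta_n(t,x)\,e^{\phi\sigma_3/2}\adj\Theta_n(0,y).
\]
So Lemma \ref{lem:max} bounds the entries of $T_n$, uniformly in $n$, on compact subsets of $\overline\HH$. The reflection identity $T_n(-\bar\zeta)^*=\adj T_n(\zeta)$ extends the bound to the other half-plane, and Montel's theorem provides $T$. The last assertion follows by taking determinants and kernels in \eqref{eq:T}.
\end{proof}

\subsection{Reflectionless solutions}

Let $\Sigma=\{\zeta_k\}$ be a finite or countable set of distinct points of $\HH$ with $\sum_k\re\zeta_k<\infty$, and let $\cB:=\prod_kb_{\zeta_k}$. We denote by $\ell=(\ell_k)$ a family of complex lines in $\C^2$, that is, a point of the compact metrizable space $(\C\mathbb P^1)^\Sigma$.

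\begin{lem}\label{lem:BP}
There is exactly one holomorphic matrix function $\Theta[\ell]$ on $\HH$ such that its columns have norm at most $1$, its determinant is $\cB$, its value at $\zeta_k$ annihilates $\ell_k$ for each $k$, and it tends to $I$ as $\zeta\to+\infty$. The limit
\[
\cQ(\ell):=-\lim_{\zeta\to+\infty}\zeta\,\Theta[\ell]_{12}(\zeta)
\]
exists, and $|\cQ|\le\sum_k\re\zeta_k$. Both $\Theta[\ell](\zeta)$ and $\cQ(\ell)$ are continuous in $\ell$, and they are smooth in $\ell$ if $\Sigma$ is finite.
\end{lem}

\begin{proof}
Define inductively $F_k:=I-(1-b_{\zeta_k})\Pi_k$, where $\Pi_k$ is the orthogonal projection onto the line $(F_{k-1}\cdots F_1)(\zeta_k)\ell_k$. This is a line because the points $\zeta_k$ are distinct. Each $F_k$ is a contraction of determinant $b_{\zeta_k}$, and $\|F_k-I\|\le2\re\zeta_k/\re\zeta$. So $F_N\cdots F_1$ converges, uniformly in $\ell$, to a function with the required properties, and
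\begin{equation}\label{eq:Q}
\cQ(\ell)=\sum_k2\re\zeta_k\,(\Pi_k)_{12}.
\end{equation}
Each $\Pi_k$ is a smooth function of $\ell_1,\dots,\ell_k$, and $|(\Pi_k)_{12}|\le\frac12$.

Let $\Theta$ and $\widetilde\Theta$ be two such functions. Since $|\cB|=1$ almost everywhere on $i\R$, Hadamard's inequality shows that their boundary values are unitary. The zero $\zeta_k$ is simple, so $\ker\Theta(\zeta_k)=\ell_k$, and this kernel contains the range of $\adj\Theta(\zeta_k)$. Hence the bounded function $\widetilde\Theta\adj\Theta$ vanishes on $\Sigma$, and $G:=\widetilde\Theta\adj\Theta/\cB=\widetilde\Theta\Theta^{-1}$ is bounded and holomorphic. Its boundary values are unitary, so $\|G\|\le1$ on $\HH$. A contraction of determinant $1$ is unitary, and a holomorphic function with unitary values is constant. Letting $\zeta\to+\infty$, we get $G=I$.
\end{proof}

Uniqueness has two consequences. First, $\Theta[\sigma_3\ell]=\sigma_3\Theta[\ell]\sigma_3$, so that $\cQ(([E_k])_k)$ is an odd function of $(E_k)_k$. Second, suppose that $\Sigma=\Sigma'\sqcup S\sqcup\Sigma''$, with $\ell_k=[\infty]$ on $\Sigma'$ and $\ell_k=[0]$ on $\Sigma''$. Let $D:=\diag(\cB',\cB'')$, where $\cB'$ and $\cB''$ are the Blaschke products of $\Sigma'$ and $\Sigma''$. Then
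\begin{equation}\label{eq:corner}
\Theta[\ell]=\Theta_S\big[(D(\zeta_k)\ell_k)_{\zeta_k\in S}\big]\,D,\qquad\cQ(\ell)=\cQ_S\big((D(\zeta_k)\ell_k)_{\zeta_k\in S}\big),
\end{equation}
where the index $S$ refers to the same construction for the set $S$.

\begin{prop}\label{prop:refl}
Let $\gamma_k\in\C^*$ be such that the data $(\zeta_k,\gamma_k)$ are symmetric. Set
\[
E_k(t,x):=\gamma_ke^{\zeta_kx-\zeta_k^3t},\qquad\ell(t,x):=([E_k(t,x)])_k,\qquad p(t,x):=\sqrt2\,\cQ(\ell(t,x)).
\]
Then $p$ is an $L^2$ solution, and $p(0)$ is the only real $L^2$ function with $a=\cB$ and norming constants $\gamma_k$.
\end{prop}

\begin{proof}
By symmetry and uniqueness, $\Theta[\ell(t,x)]$ is real for real $\zeta$, so $p$ is real. If a function has the stated data, its Jost matrix is $\Theta[\ell(0,x)]$ by Lemma \ref{lem:BP}. The Jost matrix determines the potential through \eqref{eq:ZS}, which proves uniqueness.

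\emph{Step 1.} Finite $\Sigma$. Let $\Theta:=\Theta[\ell(0,x)]$ and $\Psi:=\Theta e^{\zeta x\sigma_3/2}$. The function $\Theta$ is rational in $\zeta$ and unitary on $i\R$. Hence
\[
R:=\Psi_x\Psi^{-1}=\Theta_x\Theta^{-1}+\tfrac\zeta2\,\Theta\sigma_3\Theta^{-1}
\]
is rational, and $R(-\bar\zeta)^*=-R(\zeta)$. The kernel $[\gamma_k]$ of $\Psi(x,\zeta_k)$ does not depend on $x$, so $\Psi_x\adj\Psi$ vanishes at $\zeta_k$. Thus $R$ has no pole in $\overline\HH$, and by reflection it is a polynomial. At infinity, $\Theta=I-A/\zeta+O(\zeta^{-2})$, with $A=\sum_k2\re\zeta_k\,\Pi_k$ Hermitian. Therefore $R=\frac\zeta2\sigma_3+\frac12[\sigma_3,A]$, which is the matrix $U$ of the potential $q=A_{12}=p(0)/\sqrt2$.

As $x\to-\infty$ and $x\to+\infty$, the lines $\ell_k$ converge exponentially to $[0]$ and $[\infty]$ respectively. By \eqref{eq:corner} with $S=\emptyset$ and the smoothness of $\cQ$, the function $p(0)$ is in the Schwartz class, and $\Theta$ tends to $\diag(1,\cB)$ and $\diag(\cB,1)$. So $\Theta$ is the Jost matrix of $p(0)$, which has the stated data. By Lemma \ref{lem:T} and uniqueness, the solution with this initial value is $p(t)$.

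\emph{Step 2.} Infinite $\Sigma$. List conjugate points consecutively, and let $p_N$ be the solutions given by Step 1 for the symmetric initial segments of the data. By \eqref{eq:Q}, $p_N\to p$ uniformly. By \eqref{eq:trace}, $M[p_N]\le2\sum_k\re\zeta_k$, so $p(t)\in L^2$. Passing to the limit in \eqref{eq:ZS}, and using \eqref{eq:corner} and continuity in $\ell$ as $x\to\pm\infty$, we see that $\Theta[\ell(t,x)]$ is the Jost matrix of $p(t)$. Hence $M[p(t)]=2\sum_k\re\zeta_k=\lim M[p_N]$, and $p_N(t)\to p(t)$ in $L^2$ for each $t$. By the continuity of the flow, $p$ is a solution.
\end{proof}

The choice $\Sigma=\{\sqrt c\}$ gives exactly the solitons of velocity $c$, and $\Sigma=\{\beta\pm i\alpha\}$ gives exactly the breathers of shape $(\alpha,\beta)$; see Section \ref{app:br}.

\subsection{Proof of Theorem \ref{thm:main}(i)}\label{sec:exist}

Let $\Sigma_j$ be the set of eigenvalues of $P_j$, and let $\gamma_k^0$ be their norming constants. The sets $\Sigma_j$ are disjoint because the velocities are distinct. Their union $\Sigma$ satisfies $2\sum_k\re\zeta_k=\sum_jM[P_j]<\infty$. We define $p$ by Proposition \ref{prop:refl}, with
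\begin{equation}\label{eq:gamma}
\gamma_k:=\gamma_k^0\prod_{v(\zeta_l)>v(\zeta_k)}b_{\zeta_l}(\zeta_k)\prod_{v(\zeta_l)<v(\zeta_k)}b_{\zeta_l}(\zeta_k)^{-1}.
\end{equation}
The products converge absolutely and have no vanishing factor. So, for fixed $\Sigma$, formula \eqref{eq:gamma} is a bijection between symmetric families $(\gamma_k^0)$ and $(\gamma_k)$.

Fix $j$ and $y\in\R$. We have
\[
|E_k(t,v_jt+y)|=|\gamma_k|\exp\big(\re\zeta_k\,(y+(v_j-v(\zeta_k))t)\big).
\]
As $t\to+\infty$, the line $\ell_k(t,v_jt+y)$ thus tends to $[\infty]$ if $v(\zeta_k)<v_j$, and to $[0]$ if $v(\zeta_k)>v_j$. If we replace these lines by their limits, then $\sqrt2\,\cQ$ takes the value $P_j(t,v_jt+y)$, by \eqref{eq:corner} with $S=\Sigma_j$ and \eqref{eq:gamma}. Since $\cQ$ is uniformly continuous,
\begin{equation}\label{eq:local}
(p-P_j)(t,v_jt+y)\to0\quad\text{as }t\to+\infty,\text{ for every }y\in\R .
\end{equation}
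As $p$ is bounded, dominated convergence gives $\int pP_j\to2M[P_j]$. Moreover, $\int P_iP_j\to0$ for $i\ne j$, and $M[p]=\sum_jM[P_j]$. It remains to expand the square in $M[p-P^N]$. \qed

\section{$p$ converges to its profile at the optimal rate}\label{sec:rate}

In this section, the family is finite, $v_1<\dots<v_J$, and $\underline\beta:=\min_j\beta_j$. The solution $p$ is smooth because $\cQ$ is.

\subsection{The upper bound}

\begin{prop}\label{prop:rate}
For all integers $n,n'\ge0$, there is $C$ such that, for $t\ge0$ and $x\in\R$,
\[
|\partial_t^{n}\partial_x^{n'}(p-P)(t,x)|\le Ce^{-\theta_*t}\sum_je^{-\underline\beta|x-v_jt|}.
\]
\end{prop}

\begin{proof}
Fix $i\in\{0,\dots,J\}$, and consider the region where $x\ge v_jt$ for $j\le i$ and $x\le v_jt$ for $j>i$. We use the coordinates $z_j:=(1/E_k)_{\zeta_k\in\Sigma_j}$ for $j\le i$, and $z_j:=(E_k)_{\zeta_k\in\Sigma_j}$ for $j>i$. Then
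\[
|z_j|\le C\varepsilon_j,\qquad\text{where}\quad\varepsilon_j:=e^{-\beta_j|x-v_jt|}\le1,
\]
and $p=f(z_1,\dots,z_J)$ with $f$ smooth and odd. Let $f_j(z_j)$ be the value of $f$ when all the other variables are set to $0$.

With $z':=(z_1,\dots,z_{j-1})$, the difference $f(z',z_j,0)-f(z',0,0)-f(0,z_j,0)$ is a double integral of the second differential of $f$. This differential vanishes at the origin, so the difference is $O(|z||z'||z_j|)$. We sum over $j$, and use that $\varepsilon_j\varepsilon_{j'}\le e^{-\theta_*t}$ for $j\ne j'$:
\[
\Big|p-\sum_jf_j\Big|\le Ce^{-\theta_*t}\sum_j\varepsilon_j .
\]
For $j\in\{i,i+1\}$, we have $f_j=P_j$ by \eqref{eq:corner} and \eqref{eq:gamma}. For $j<i$,
\[
|f_j|+|P_j|\le C\varepsilon_j=Ce^{-\beta_j(v_i-v_j)t}e^{-\beta_j|x-v_it|}\le Ce^{-\theta_*t}e^{-\underline\beta|x-v_it|},
\]
and the case $j>i+1$ is symmetric. This proves the estimate for $n=n'=0$. The derivatives $\partial_t$ and $\partial_x$ act on functions of $z$ as diagonal linear vector fields. These preserve smoothness and oddness, and commute with the restrictions $f\mapsto f_j$. So the same proof applies to the derivatives.
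\end{proof}

\subsection{Proof of Theorem \ref{thm:finite}(i)}

Proposition \ref{prop:rate} shows that the upper limit is finite. Suppose that it is $0$ for some $s$. Choose $j$ such that the set $\mathcal I:=\{l\neq j:\beta_l|v_l-v_j|=\theta_*\}$ is not empty, and let $t_n\to+\infty$. The function $r:=p-P$ satisfies
\[
r_t+\big(r_{xx}+r(p^2+pP+P^2)\big)_x=-\Big(P^3-\sum_lP_l^3\Big)_x .
\]
The functions $e^{\theta_*t_n}r(t_n+t,v_jt_n+y)$ tend to $0$ as distributions, and all their derivatives are locally bounded by Proposition \ref{prop:rate}. So they tend to $0$ in $\mathcal C^\infty_\loc(\R^2)$, and
\begin{equation}\label{eq:source}
e^{\theta_*t_n}\,\partial_y\Big(P^3-\sum_lP_l^3\Big)(t_n,v_jt_n+y)\to0\quad\text{locally uniformly in }y .
\end{equation}
Along a subsequence, the phases of all the breathers converge. Then $P_j(t_n,v_jt_n+\cdot)$ tends to a soliton or breather profile $w$. By the tail expansions of Section \ref{app:br},
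\[
e^{\theta_*t_n}\sum_{l\neq j}P_l(t_n,v_jt_n+y)\to h(y):=\sum_{l\in\mathcal I}\re\big(h_le^{\pm\lambda_ly}\big).
\]
Here $\lambda_l\in\Sigma_l$, the sign is that of $v_l-v_j$, and $h_l\ne0$, with $h_l$ real if $P_l$ is a soliton. Thus $h$ is a nonzero combination of exponentials with nonzero exponents.

By \eqref{eq:source}, $w^2h$ is constant. The constant is not $0$, since $w$ and $h$ are analytic and not identically zero. This is impossible for a breather, which has mean zero and so vanishes somewhere. For a soliton, $h$ would be a nonzero multiple of a translate of $\cosh^2(\beta_jy)$. This function contains the exponential with exponent $0$, which contradicts the linear independence of exponentials. \qed

\section{Uniqueness}\label{sec:uniq}

\subsection{The multi-breather is the only solution of least mass that contains the profile}

\begin{proof}[Proof of Theorem \ref{thm:main}(iii)]
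Fix $j$ and the corresponding sequence $(t_n)$. Along a subsequence, the unimodular numbers $e^{(\zeta_kv_j-\zeta_k^3)t_n}$, for $\zeta_k\in\Sigma_j$, converge to limits $\epsilon_k$. Then $P_j(t_n,\cdot+v_jt_n)$ converges to the reflectionless function $w$ with eigenvalues $\Sigma_j$ and norming constants $\gamma^0_k\epsilon_k$. By assumption, $u(t_n,\cdot+v_jt_n)\rightharpoonup w$. Since $a_u$ is invariant under the flow and under translations, Lemma \ref{lem:weak} gives $a_u=A_-A_+a_w$. So $a_u$ vanishes on $\Sigma_j$.

This holds for every $j$, and \eqref{eq:trace} gives $M[u]\ge\sum_jM[P_j]$. In case of equality, $\mu=0$, and the zeros of $a_u$ are exactly the points of $\Sigma$, all simple. By Proposition \ref{prop:refl} and the bijection \eqref{eq:gamma}, $u$ is then the solution constructed in Section \ref{sec:exist} for some family $(\widetilde P_j)$ with the same eigenvalues and with norming constants $\widetilde\gamma_k^0$. We apply \eqref{eq:local} to this family. It shows that $w$ is also the limit of $\widetilde P_j(t_n,\cdot+v_jt_n)$, so that its norming constants are $\widetilde\gamma^0_k\epsilon_k$. Hence $\widetilde\gamma_k^0=\gamma_k^0$ for all $k$, and $u=p$.
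\end{proof}

\subsection{A solution converging to a profile of finite mass has finite mass}

We use the following results of Killip, Vi\c san and Zhang \cite[Section 4]{KVZ}; see also \cite{KT1,HKV}. Let $-\frac12<r\le0$ and $\kappa\ge1$, and let $q\in H^r$ be real.
\begin{itemize}
\item The operators $(\kappa\mp\partial)^{-1/2}q(\kappa\pm\partial)^{-1/2}$ have Hilbert-Schmidt norm at most $C_r\kappa^{-1/2-r}\|q\|_{H^r}$. Their product $K$ satisfies $\re\tr K=\int\frac{2\kappa|\hat q(\xi)|^2}{4\kappa^2+\xi^2}\,d\xi$.
\item For $r<0$, every $H^r$ solution is bounded in $H^r$, globally in time. It conserves $\mathfrak a(\kappa;q):=\re\sum_{n\ge1}\frac1n\tr K^n$ for all large $\kappa$.
\end{itemize}
The second point is proved there for Schwartz solutions, with bounds that depend only on the $H^r$ norm of the data, and it extends by the continuity of the flow. By the first point, on any ball of $H^r$ and for $\kappa$ large, $\mathfrak a(\kappa;\cdot)$ is Lipschitz and
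\begin{equation}\label{eq:KVZ}
\Big|2\kappa\,\mathfrak a(\kappa;q)-\int\frac{4\kappa^2|\hat q(\xi)|^2}{4\kappa^2+\xi^2}\,d\xi\Big|\le C_r\,\kappa^{-1-4r}\|q\|_{H^r}^4 .
\end{equation}

\begin{lem}\label{lem:low}
Let $u$ be an $H^s$ solution, $s>-\frac12$. Assume that $\|u(t_n)-f_n\|_{H^\sigma}\to0$ for some $\sigma\in\R$, some times $t_n$, and some real $f_n\in L^2$ with $\limsup M[f_n]\le M_0<\infty$. Then $u$ is an $L^2$ solution and $M[u]\le M_0$.
\end{lem}

\begin{proof}
We may assume that $s<0$. Both $u(t_n)$ and $f_n$ are bounded in $H^s$, so by interpolation their difference tends to $0$ in $H^r$ for all $r<s$. Let $q_0:=u(0)/\sqrt2$. For $\kappa$ large, conservation and \eqref{eq:KVZ} with $r=0$ give
\[
2\kappa\,\mathfrak a(\kappa;q_0)=\lim_{n\to\infty}2\kappa\,\mathfrak a(\kappa;f_n/\sqrt2)\le M_0+C\kappa^{-1}.
\]
Hence, whenever $q_0\in H^r$ with $-\frac12<r\le0$, we have for $\kappa$ large
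\[
\int\frac{4\kappa^2|\hat q_0(\xi)|^2}{4\kappa^2+\xi^2}\,d\xi\le M_0+C\kappa^{-1-4r}.
\]
If $r>-\frac14$, we conclude by letting $\kappa\to\infty$. If $r\le-\frac14$, we get $\int_{|\xi|\le\kappa}|\hat q_0|^2\le C\kappa^{-1-4r}$, so that $q_0\in H^{r'}$ whenever $r'+\frac12<2(r+\frac12)$. Starting from $r=s$, we reach the first case in finitely many steps.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(ii)}

For fixed $N$, the objects $P_1,\dots,P_N$ separate as $t\to+\infty$. So \eqref{eq:hyp} allows us to choose $N_n\to\infty$, and then $t_n\to+\infty$, such that
\[
\|u(t_n)-P^{N_n}(t_n)\|_{H^\sigma}\to0,\qquad M[P^{N_n}(t_n)]\le\sum_jM[P_j]+\frac1n,
\]
and such that $\|(P^{N_n}-P_j)(t_n,\cdot+v_jt_n)\|_{L^2(-n,n)}\le1/n$ for each index $j\le N_n$. By Lemma \ref{lem:low}, $u$ is an $L^2$ solution with $M[u]\le\sum_jM[P_j]$. For each $j$, the sequence $(u-P_j)(t_n,\cdot+v_jt_n)$ is bounded in $L^2$ and tends to $0$ as a distribution, hence weakly in $L^2$. By part (iii), $u=p$. \qed

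\subsection{Proof of Theorem \ref{thm:finite}(ii)}

Suppose that such a solution $u$ exists. By Lemma \ref{lem:low}, it is an $L^2$ solution. Let $v_*$ be a repeated velocity, and let $G$ be the sum of the $P_j$ that have this velocity. By Dirichlet's theorem on simultaneous approximation, there are $t_n\to+\infty$ such that $G(t_n+t,v_*t_n+x)\to G(t,x)$. Then $u_n(t,x):=u(t_n+t,v_*t_n+x)$ converges weakly to $G(t,\cdot)$ for each $t$. By Lemma \ref{lem:weak} and dominated convergence, $u_n\to G$ in $L^2_\loc(\R^2)$.

The local smoothing theorem \cite[Theorem 1.3]{HKV} bounds an $L^2$ solution in $L^2_{t,\loc}H^1_{x,\loc}$ in terms of its mass, and gives continuous dependence on the data in that space. So the $u_n$ solve \eqref{mKdV} in the sense of distributions, and they are bounded in $L^6_\loc(\R^2)$ by the Gagliardo-Nirenberg inequality. Therefore $u_n\to G$ in $L^3_\loc(\R^2)$, and $G$ solves \eqref{mKdV}. Each $P_j$ also does, so $G^3=\sum_{v_j=v_*}P_j^3$. This contradicts Lemma \ref{lem:cube} of the Appendix. \qed

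\section{Every solution splits into bound states and radiation}\label{sec:res}

Let $u$ be an $L^2$ solution, $a:=a_u$, and $t_n\to+\infty$. We call a sequence $(x_n)$ a \emph{frame} if $x_n/t_n\to v_*\in[-\infty,+\infty]$, if $u(t_n,\cdot+x_n)$ has a weak limit $w$, and if the Jost matrices of these translates converge to $\Theta_w\diag(A_-,A_+)$ as in Lemma \ref{lem:weak}. Every sequence becomes a frame after extraction. In a frame, the convergence to $w$ holds in $L^2_\loc$, and
\[
a=A_-A_+a_w .
\]

\subsection{Weak limits are bound states}

\begin{prop}\label{prop:bound}
In any frame, $w$ is either $0$ or a bound state of velocity $v_*$. Moreover, $\mu_{A_+}$ vanishes on $\{\xi:-3\xi^2<v_*\}$, and $\mu_{A_-}$ vanishes on $\{\xi:-3\xi^2>v_*\}$.
\end{prop}

\begin{proof}
Fix $x,y\in\R$. Let $m_n^\pm$ be the columns of $\Theta(t_n,x_n+x,\cdot)$, let $m_0^\pm$ be those of $\Theta(0,y,\cdot)$, and set $\phi_n:=\zeta(x_n+x-y)-\zeta^3t_n$. By Lemma \ref{lem:T}, there are entire matrices $T_n$, unitary on $i\R$, such that for all $\eta\in\C^2$
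\begin{equation}\label{eq:three}
a\,T_n\eta=e^{\phi_n/2}\det(\eta,m_0^+)\,m_n^-+e^{-\phi_n/2}\det(m_0^-,\eta)\,m_n^+ .
\end{equation}

\emph{Step 1.} The spectral data of $w$ lie on the curve $v(\zeta)=v_*$.

Let $\zeta_0\in\overline\HH$ with $v(\zeta_0)<v_*$. Let $\Omega$ be a disc centered at $\zeta_0$ on whose closure $v<v_*$. Since
\[
\re\phi_n=\re\zeta\,\big(x_n+x-y-v(\zeta)t_n\big),
\]
the function $\re\phi_n$ is nonnegative on $\Omega\cap\HH$ for $n$ large, and it tends to $+\infty$ at each point there. The function $G_n:=e^{-\phi_n/2}(T_n)_{11}$ is entire and bounded by $1$ on $i\R$. By \eqref{eq:three},
\[
aG_n=m^+_{0,2}\,m^-_{n,1}-e^{-\phi_n}m^-_{0,2}\,m^+_{n,1},
\]
so $|aG_n|\le2$ on $\Omega\cap\HH$. Lemma \ref{lem:max} gives $|G_n|\le e^{C\re\zeta}$ on the part of $\HH$ in a smaller disc. Neither this disc nor $C$ depends on $n$, $x$ or $y$. Letting $n\to\infty$, we obtain there
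\[
|m^+_{0,2}|\,|A_-|\,|m^-_{w,1}(x)|\le|a|\,e^{C\re\zeta}.
\]
Now let $y\to+\infty$ and $x\to-\infty$, and divide by $|A_-|$, whose zeros are isolated. This yields
\[
|A_+(\zeta)\,a_w(\zeta)|\ge e^{-C\re\zeta}\qquad\text{for $\zeta\in\HH$ near $\zeta_0$.}
\]
If $\zeta_0\in\HH$, it follows that $a_w(\zeta_0)\neq0$. If $\zeta_0=i\xi_0$, the Poisson integral of $\mu_{A_+}+\mu_w$ tends to $0$ uniformly at the boundary near $\zeta_0$. So this measure vanishes near $\xi_0$.

If $v(\zeta_0)>v_*$, we argue in the same way with $e^{\phi_n/2}(T_n)_{22}$, letting $y\to-\infty$ and $x\to+\infty$. This gives the same lower bound for $|A_-a_w|$.

We have proved the last assertion of the proposition. We have also shown that every zero of $a_w$ has velocity $v_*$, and that $\mu_w$ is carried by the set $\{-3\xi^2=v_*\}$, which has at most two points. If $v_*=\pm\infty$, then $w=0$ by \eqref{eq:trace}. From now on, $v_*$ is finite and $x=y=0$.

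\emph{Step 2.} A Wronskian.

Let $\eta\in\C^2$ be a unit vector and $\chi$ a linear form of norm $1$ on $\C^2$. Set
\[
f_n:=\det(\eta,m_0^+)\,\chi(m_n^-),\qquad g_n:=\det(m_0^-,\eta)\,\chi(m_n^+).
\]
These functions are holomorphic and bounded by $1$ on $\HH$. Let $Y_n:=e^{\phi_n/2}f_n$ and $Z_n:=e^{-\phi_n/2}g_n$. By \eqref{eq:three}, $X_n:=Y_n+Z_n$ is the product of $a$ and an entire function. With primes denoting derivatives in $\zeta$, the Wronskian $W_n:=Z_nY_n'-Y_nZ_n'$ has the two expressions
\begin{equation}\label{eq:W}
W_n=X_nY_n'-Y_nX_n'=\phi_n'f_ng_n+g_nf_n'-f_ng_n' .
\end{equation}
The second one and Cauchy's estimates show that, locally uniformly on $\HH$,
\begin{equation}\label{eq:Wlim}
\frac{W_n}{t_n}\to(v_*-3\zeta^2)\,A_-A_+\Phi,
\end{equation}
where
\[
\Phi:=\det(\eta,m_0^+)\,\det(m_0^-,\eta)\,\chi(m_w^-(0,\cdot))\,\chi(m_w^+(0,\cdot)).
\]

\emph{Step 3.} The zeros of $a_w$ are simple.

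Let $\lambda$ be a zero of $a_w$, and let $d$ be its multiplicity as a zero of $a$. By the first expression in \eqref{eq:W}, each $W_n$ vanishes at $\lambda$ to order at least $d-1$, and so does the limit \eqref{eq:Wlim}. Jost solutions do not vanish, so we can choose $\eta$ and $\chi$ with $\Phi(\lambda)\ne0$. Moreover, $v_*-3\lambda^2\ne0$: this number is not real if $\lambda\notin\R$, and it equals $-2\lambda^2$ if $\lambda\in\R$. Hence $A_-A_+$ vanishes at $\lambda$ to order at least $d-1$, and $\lambda$ is a simple zero of $a_w$.

\emph{Step 4.} The measure $\mu_w$ has no atom.

Fix $\xi_0\in\R$. We use the variable $\omega:=1/(\zeta-i\xi_0)$, which also ranges over $\HH$. For a scalar or vector function $f$, set
\[
\tau(f):=-\limsup_{\omega\to+\infty}\frac{\log|f|}\omega .
\]
For bounded holomorphic scalar functions $f\not\equiv0$, the number $-\tau(f)$ is the mean type of $f$ in the variable $\omega$. We recall from \cite[Chapter 6]{RR} that $\tau$ is then additive under products, that $|f|\le\|f\|_\infty e^{-\tau(f)\re\omega}$, and that $\tau(f)=\mu_f(\{\xi_0\})$ for $f\in\cA$.

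We first choose $\eta$ and $\chi$ so that $\tau(\Phi)=0$. For any $L^2$ potential, $\tau(m^-(x,\cdot))$ does not depend on $x$, by \eqref{eq:ZS} and Gronwall's lemma, because $\zeta$ stays bounded as $\omega\to+\infty$. It is at most the value of $-\log|m^-_1(x,\cdot)|$ at $\omega=1$, which tends to $0$ as $x\to-\infty$. So $\tau(m^-)=0$, and likewise $\tau(m^+)=0$. Consequently, two independent linear forms applied to the same vector $m^\pm$ cannot both give a function with $\tau>0$. Each of the four factors of $\Phi$ thus has $\tau=0$, except for at most one direction of $\eta$ or $\chi$. We avoid these directions.

Let $\rho:=\tau(a)$. On the half-plane $\re\omega\ge\frac12$, the variable $\zeta$ is bounded. Hence, for fixed $n$, the functions $Y_n$ and $e^{\rho\omega}X_n$ are bounded there. By Cauchy's estimates, $\partial_\omega Y_n$ and $e^{\rho\omega}\partial_\omega X_n$ are bounded on $\re\omega\ge1$. Since $\partial_\omega=-\omega^{-2}\partial_\zeta$, the first expression in \eqref{eq:W} shows that $e^{\rho\omega}\omega^{-2}W_n$ is bounded on $\re\omega\ge1$, by a constant that may depend on $n$.

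On the other hand, $|\partial_\omega f_n|\le1$, $|\partial_\omega g_n|\le1$ and $|\partial_\omega\phi_n|\le Ct_n$ on $\re\omega\geq1$. So the second expression gives $|\omega^{-2}W_n|\le Ct_n$ on the line $\re\omega=1$, with $C$ independent of $n$. By the maximum principle for bounded functions in a half-plane,
\[
|\omega^{-2}W_n|\le Ct_n\,e^{-\rho(\re\omega-1)}\qquad\text{for }\re\omega\ge1 .
\]
We divide by $t_n$ and use \eqref{eq:Wlim}. The nonzero rational factor $\omega^{-2}(v_*-3\zeta^2)$ does not affect $\tau$. Therefore
\[
\tau(A_-A_+)=\tau(A_-A_+\Phi)\ge\rho=\tau(A_-A_+)+\tau(a_w),
\]
and $\mu_w(\{\xi_0\})=\tau(a_w)=0$. Together with Step 1, this gives $\mu_w=0$ and completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:res}(i)}

We say that a frame \emph{carries} the pair $(\lambda,i)$ if $a_w(\lambda)=0$ and $A_-$ vanishes at $\lambda$ to order exactly $i-1$. In that case, $\lambda$ is an eigenvalue of $u$, of some multiplicity $d$, and $1\le i\le d$. By Proposition \ref{prop:bound}, every frame with $w\ne0$ carries at least one pair.

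\emph{Step 1.} Comparison of two frames.

Let $(x_n)$ and $(\widetilde x_n)$ be frames. If $\widetilde x_n-x_n$ has a finite limit, then $\widetilde w$ is a translate of $w$ and $\widetilde A_\pm=A_\pm$, so the two frames carry the same pairs. If $\widetilde x_n-x_n\to+\infty$, Lemma \ref{lem:jost}(b) gives
\[
|\widetilde A_-|\,|m^-_{\widetilde w}(\widetilde x)|\le|A_-|\,|m_w^-(x)|\qquad\text{for all }x,\widetilde x\in\R .
\]
Letting $\widetilde x\to-\infty$ and $x\to+\infty$, we get $|\widetilde A_-|\le|A_-a_w|$. So the two frames have no pair in common.

\emph{Step 2.} Every pair is carried by some frame.

Let $a=b_\lambda^d\,a_1$ with $a_1(\lambda)\ne0$, and let $1\le i\le d$. Choose $\zeta_*\neq\lambda$ so close to $\lambda$ that $\epsilon:=|b_\lambda(\zeta_*)|$ satisfies $\epsilon^{1/2}<|a_1(\zeta_*)|$. If $a=ff_1$ with $f,f_1\in\cA$, and $f$ vanishes at $\lambda$ to order $o$, then $|a_1|\le|f/b_\lambda^o|\le1$. Hence
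\begin{equation}\label{eq:order}
\epsilon^{o+1/2}<|f(\zeta_*)|\le\epsilon^o .
\end{equation}
As $x$ runs over $\R$, the quantity $|m^-(t_n,x,\zeta_*)|$ decreases from $1$ to $|a(\zeta_*)|\le\epsilon^d$. Let $x_n$ be a point where it equals $\epsilon^{i-1/2}$, and extract a frame. In the limit,
\[
|(A_-a_w)(\zeta_*)|\le\epsilon^{i-1/2}\le|A_-(\zeta_*)| .
\]
By \eqref{eq:order}, the order of $A_-$ at $\lambda$ is at most $i-1$, and that of $A_-a_w$ is at least $i$. The zeros of $a_w$ are simple, so the frame carries $(\lambda,i)$.

\emph{Step 3.} Conclusion.

By a diagonal extraction, we have one frame for each pair, and the difference of any two of these frames has a limit in $[-\infty,+\infty]$. We keep one frame in each class of frames at finite distance, and we call the remaining ones $(x^j_n)$, with limits $w_j$. By Step 1, each pair is carried by exactly one of them. A frame carries at most one pair with a given $\lambda$. This proves the assertion on the eigenvalues. By \eqref{eq:trace}, we get $\sum_jM[w_j]=M[u]-\mu(\R)$, and weak convergence gives $M[r^N_n]\to M[u]-\sum_{j\le N}M[w_j]$.

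Now consider any subsequence and any points $y_n$. After a further extraction, $(y_n)$ is a frame and each $y_n-x_n^j$ has a limit in $[-\infty,+\infty]$. If all these limits are infinite, the frame $(y_n)$ carries no pair, so its limit is $0$. Otherwise exactly one of them is finite, and the limit of the frame is a translate of that $w_j$. Hence $r_n^N(\cdot+y_n)$ converges in $L^2_\loc$, either to $0$ or to a translate of some $w_j$ with $j>N$. It follows that
\[
\limsup_{n\to\infty}\|r_n^N\|_\ul\le\Big(2\sum_{j>N}M[w_j]\Big)^{1/2},
\]
which tends to $0$ as $N\to\infty$. \qed

\subsection{Proof of Theorem \ref{thm:res}(ii)}

The data $(\zeta_k,\gamma_k\delta_k)$ are symmetric because $\mu$ is even, so $p$ is given by Proposition \ref{prop:refl}. It is enough to show that if $t_n\to+\infty$ and $(x_n)$ is a frame for both $u$ and $p$, then the two limits $w$ and $\widetilde w$ coincide. We denote the corresponding factors by $A_\pm$ and $\widetilde A_\pm$. We may assume that $\gamma_ke^{\zeta_kx_n-\zeta_k^3t_n}\to E_k\in\C\cup\{\infty\}$ for every $k$. Then
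\[
\Theta_w(0,\zeta_k)\diag\big(A_-(\zeta_k),A_+(\zeta_k)\big)\,[E_k]=0 .
\]
The simple zero $\zeta_k$ of $a$ is a zero of exactly one of $A_-$, $A_+$ and $a_w$. In these three cases, we have respectively $E_k=\infty$, $E_k=0$ and $E_k\in\C^*$. In the last case, the norming constant of $w$ is $E_kA_-(\zeta_k)/A_+(\zeta_k)$. The same holds for $p$, with $\delta_kE_k$ in place of $E_k$. Hence $w$ and $\widetilde w$ have the same eigenvalues, and $\widetilde A_\pm$ is the Blaschke factor of $A_\pm$.

If there is no such eigenvalue, then $w=\widetilde w=0$ by Proposition \ref{prop:bound}. If $\zeta_k$ is one of them, then $v_*=v(\zeta_k)$. By Proposition \ref{prop:bound} and the assumption on atoms, $\mu_{A_-}$ and $\mu_{A_+}$ are the restrictions of $\mu$ to $\{-3\xi^2<v_*\}$ and $\{-3\xi^2>v_*\}$. So $A_-/A_+=\delta_k\widetilde A_-/\widetilde A_+$ at $\zeta_k$. The reflectionless functions $w$ and $\widetilde w$ therefore have the same norming constants, and they are equal by Proposition \ref{prop:refl}. The last sentence of (ii) follows from the bijection \eqref{eq:gamma}.

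Finally, let $u(0)\in H^1$. Then $u$ is bounded in $H^1$, by conservation of mass and energy. By \eqref{eq:Q}, $p$ and the $w_j$ are uniformly continuous in $x$, and for $p$ this is uniform in $t$. So all the local convergences used in the proofs of (i) and (ii) are locally uniform. Since $\|w_j\|_{L^\infty}\le M[w_j]$ by Lemma \ref{lem:BP}, both proofs apply to the $L^\infty$ norm. \qed

\section{Appendix}

\subsection{The Lax pair}\label{app:lax}

For a Schwartz solution, $q_t+q_{xxx}+6q^2q_x=0$. Let
\[
V:=\begin{pmatrix}-\frac12\zeta^3-\zeta q^2&-\zeta^2q-\zeta q_x-q_{xx}-2q^3\\[2pt] \zeta^2q-\zeta q_x+q_{xx}+2q^3&\frac12\zeta^3+\zeta q^2\end{pmatrix}.
\]
A direct computation gives $U_t-V_x+[U,V]=0$. So, with $\Psi$ as in the proof of Lemma \ref{lem:T}, the columns of $\Psi_t-V\Psi$ solve \eqref{eq:ZS}. The first column is $e^{(\zeta x-\zeta^3t)/2}$ times $m^-_t-(V+\frac12\zeta^3)m^-$, and this last vector tends to $0$ as $x\to-\infty$. It vanishes by Lemma \ref{lem:jost}(a). The second column is treated in the same way at $+\infty$. Hence $\Psi_t=V\Psi$.

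\subsection{Solitons and breathers as reflectionless solutions}\label{app:br}

If $\Sigma=\{\beta\}$ and $E$ is real, \eqref{eq:Q} gives $\cQ=2\beta E/(1+E^2)$. With $E=\pm e^{\beta(x-x_0-\beta^2t)}$, the function $\sqrt2\,\cQ$ is the soliton of velocity $\beta^2$.

For any finite $\Sigma$, let $\eta_k:=E_ke_1+e_2$. We have $\Theta(\zeta)=(\Theta(-\bar\zeta)^*)^{-1}$, and the residue of $\Theta^{-1}$ at $\zeta_k$ has range $\C\eta_k$. So $\Theta=I-\sum_k\nu_k\eta_k^*/(\zeta+\bar\zeta_k)$ for some vectors $\nu_k\in\C^2$. The first components $n_k$ of these vectors satisfy
\[
\cQ=\sum_kn_k,\qquad\sum_kn_k\,\frac{1+\bar E_kE_l}{\bar\zeta_k+\zeta_l}=E_l\quad\text{for all }l .
\]
For $\zeta_1=\bar\zeta_2=\beta+i\alpha$ and $E_1=\bar E_2=E$, we solve this $2\times2$ system and find
\begin{equation}\label{eq:br}
\cQ=4\alpha\beta\,\frac{\alpha(1+|E|^2)\re E+\beta(1-|E|^2)\im E}{\alpha^2(1+|E|^2)^2+4\beta^2(\im E)^2}.
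\end{equation}
With $\gamma_1=e^{\beta x_2+i\alpha x_1}$, we have $E=e^{\beta y_2+i\alpha y_1}$, and \eqref{eq:br} becomes
\[
\cQ=2\alpha\beta\,\frac{\alpha\cosh(\beta y_2)\cos(\alpha y_1)-\beta\sinh(\beta y_2)\sin(\alpha y_1)}{\alpha^2\cosh^2(\beta y_2)+\beta^2\sin^2(\alpha y_1)}.
\]
This is the breather divided by $\sqrt2$.

For both objects, $\cQ=L_0(E)+O(|E|^3)$ as $E\to0$ and $\cQ=L_\infty(1/E)+O(|E|^{-3})$ as $E\to\infty$, where $L_0$ and $L_\infty$ are nonzero $\R$-linear forms.

\subsection{A sum of objects with the same velocity is not a solution}

\begin{lem}\label{lem:cube}
Let $P_1,\dots,P_J$, with $J\ge2$, be solitons or breathers with the same velocity, no two of which are opposite. Then $(\sum_jP_j)^3\not\equiv\sum_jP_j^3$ on $\R^2$.
\end{lem}

\begin{proof}
Assume that the identity holds.

\emph{Step 1.} No two objects have the same eigenvalues.

Each $P_j$ is a rational function of the exponentials $E_k$, once we treat $\bar E$ in \eqref{eq:br} as a second variable $E'$. So the identity extends meromorphically to $(t,x)\in\C^2$. The expression \eqref{eq:br} tends to $0$ when each of $E$ and $E'$ tends to $0$ or to $\infty$. When $E'\to0$ with $E$ fixed, it tends to $2\zeta\widetilde E/(1+\widetilde E^2)$, where $\zeta=\beta+i\alpha$ and $\widetilde E=-i\beta E/\alpha$.

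Fix an eigenvalue $\zeta$ with $\im\zeta\ge0$. We take $t=\epsilon r$ and $x=y+\zeta^2t$, where $\epsilon\in\C$ and $r\to+\infty$. Then $e^{\lambda x-\lambda^3t}=e^{\lambda y}e^{\lambda(\zeta^2-\lambda^2)\epsilon r}$. For generic $\epsilon$, this tends to $0$ or $\infty$ for every eigenvalue $\lambda\ne\zeta$. Changing the sign of $\epsilon$ if needed, we may assume that it tends to $0$ for $\lambda=\bar\zeta$ when $\zeta\notin\R$. In the limit, only the $n$ objects with eigenvalue $\zeta$ remain. With $z=e^{\zeta y}$, we obtain
\[
S^3=\sum_{j=1}^nS_j^3,\qquad\text{where}\quad S_j:=\frac{g_jz}{1+g_j^2z^2},\quad S:=\sum_{j=1}^nS_j .
\]
The numbers $g_j\ne0$ are a common multiple of the norming constants, so no two of them are opposite.

Each $S_j$ solves $(z\partial_z)^2f=f-8f^3$, and therefore so does $S$. A power series solution that vanishes at $0$ is determined by its first coefficient. Hence $S=gz/(1+g^2z^2)$ with $g=\sum_jg_j$. Every point $i/g_j$ is a pole of $S$, so $g_j^2=g^2$ for all $j$. Thus the $g_j$ are all equal, and $n=1$.

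\emph{Step 2.} Conclusion.

The objects have the same velocity and different eigenvalues, so their decay rates are distinct, say $\beta_1<\beta_2<\cdots$. As $x\to-\infty$, we have $P_j(0,x)=e^{\beta_jx}(h_j(x)+o(1))$, where $h_j$ is a nonzero trigonometric polynomial. Hence, at $t=0$,
\[
\Big(\sum_jP_j\Big)^3-\sum_jP_j^3=e^{(2\beta_1+\beta_2)x}\big(3h_1^2h_2+o(1)\big).
\]
The nonzero trigonometric polynomial $h_1^2h_2$ does not tend to $0$ at $-\infty$. This is a contradiction.
\end{proof}

\end{document}
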